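\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\tr}{\mathfrak{t}}
\newcommand{\Lip}{\operatorname{Lip}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Cold solutions of the three dimensional Vlasov--Poisson system beyond shell crossing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the repulsive or attractive Vlasov--Poisson system on $\R^3$ with cold initial data $\rho_0(x)\delta(v-u_0(x))$. The pressureless Euler--Poisson equations describe the solution until particle trajectories cross and the density becomes infinite. We prove that the solution continues as a measure carried by a three dimensional sheet in phase space, with any number of streams. It exists for as long as the sheet stays regular, its caustics are crossed transversally, and no set of positive length collapses to a point, and it is unique in this class. No smallness or symmetry is assumed. In particular, the solution continues past a nondegenerate first shell crossing. For small mass we also obtain global solutions in which every particle passes through a caustic, and which then undergo modified scattering.

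The proof slices the sheet into charged surfaces, whose fields stay bounded during the collapse, and integrates these fields in time along the trajectories that cross them. The resulting estimates lose one logarithm, which is absorbed by a decreasing H\"older exponent.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article concerns a three dimensional collisionless gas at zero temperature. The gas is described by a measure $M(t)$ on $\R^3_x\times\R^3_v$ that solves the Vlasov--Poisson system
\begin{equation}\label{VP}
\partial_tM+v\cdot\nabla_xM+\kappa\operatorname{div}_v(EM)=0,\qquad E=K*\varrho,\qquad \varrho=\int M\,dv,\qquad K(x)=\frac{x}{|x|^3},
\end{equation}
and its initial value is \emph{cold}, or monokinetic:
\begin{equation}\label{cold}
M(0)=\rho_0(x)\,\delta(v-u_0(x)).
\end{equation}
For $\kappa=1$ this models a cold beam of charges, and for $\kappa=-1$ cold dark matter. Pausader, Widmayer and Yang \cite[Section 1.4]{PWY}, after treating the sum of a Dirac mass and a density, ask for a study of \eqref{VP} for measures whose support has intermediate dimension. The data \eqref{cold} are the basic example.

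We label particles by their initial position $a$, and look for $M(t)$ as the image of $\rho_0\,da$ under $(X,V)(t,\cdot)$, where $V=\partial_tX$ and
\begin{equation}\label{Lag}
\partial_t^2X(t,a)=\N(X)(t,a):=\kappa\int K\big(X(t,a)-X(t,a')\big)\rho_0(a')\,da',\qquad (X,V)(0,a)=(a,u_0(a)).
\end{equation}
While $X(t,\cdot)$ is a diffeomorphism, \eqref{Lag} is the pressureless Euler--Poisson system. This stage often ends in finite time with \emph{shell crossing}: the Jacobian $\det\nabla X$ vanishes and the sheet folds. Several velocities then coexist at one point, and $\varrho$ is infinite on the \emph{caustics}, the sets of critical values of $X(t,\cdot)$. Near a fold the field $E$ is only H\"older continuous, and the particles that form the caustic are tangent to it. Neither the fluid theory nor the kinetic theory for bounded densities applies. Our aim is to solve \eqref{Lag} in this regime.

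\subsection{Main results}
Throughout, $B\subset\R^3$ is an open ball, $0\le\rho_0\in C^2_c(B)$, and $u_0\in C^2(\R^3;\R^3)$ is bounded together with its first two derivatives. Labels range over $\R^3$, those outside $\operatorname{supp}\rho_0$ being test particles. For a pair $(X,V)$ of functions of $a$, set
\begin{equation}\label{deft}
\tr(X,V):=\inf\left\{|n^T\nabla X(a')|+\frac{|X(a)-X(a')|}{|a-a'|}+\frac{|n\cdot(V(a)-V(a'))|}{|a-a'|}\right\},
\end{equation}
where the infimum is over $a'\in B$, $a\in\R^3\setminus\{a'\}$ and unit vectors $n$. The first term vanishes when $a'$ lies on a caustic with normal $n$. The condition $\tr>0$ thus says that any other particle at the same place has a different normal velocity. It holds automatically if $\nabla X$ is invertible on $\overline B$, and it is stable under perturbations that are small in the Lipschitz norm.

\begin{definition}\label{def:sol}
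A \emph{motion} on $[0,T]$ is a map $X:[0,T]\times\R^3\to\R^3$ such that $X$ and $V=\partial_tX$ are continuous. It is \emph{transversal} if for some $\gamma>0$
\[
\sup_t\big(\|\nabla X(t)\|_{C^\gamma}+\|V(t)\|_{W^{1,\infty}}\big)<\infty,\qquad \inf_t\tr(X(t),V(t))>0 .
\]
A \emph{transversal solution} is a transversal motion that satisfies \eqref{Lag}, integrated in time, for every $a$.
\end{definition}

By Lemma \ref{lem:force} below, for such a motion the integral in \eqref{Lag} converges absolutely for every $a$ and almost every $t$, and it is bounded. A transversal solution therefore yields a solution $M$ of \eqref{VP} in the sense of distributions, with no ambiguity in the product $EM$.

\begin{theorem}\label{thm:main}
Let $\kappa=\pm1$. There are $T^*\in(0,\infty]$ and a map $X$ on $[0,T^*)\times\R^3$ that is a transversal solution on $[0,T]$ for every $T<T^*$. Every transversal solution is a restriction of $X$. If $T^*<\infty$, then one of the following occurs:
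\begin{enumerate}
\item $\sup_{t<T^*}\big(\|\nabla X(t)\|_{C^\gamma}+\|V(t)\|_{W^{1,\infty}}\big)=\infty$ for every $\gamma>0$;
\item $\inf_{t<T^*}\tr(X(t),V(t))=0$;
\item the limit $X(T^*,\cdot)$ exists and is constant on a subset of $\overline B$ of positive one dimensional Hausdorff measure.
\end{enumerate}
\end{theorem}

Blow-up of the density is not on this list, and the solution can be followed through it.

\begin{corollary}\label{cor:first}
Let $X$ solve \eqref{Lag} on $[0,T_*)$, with each $X(t,\cdot)$ a diffeomorphism. Assume that $\nabla X$ is bounded in $C^\gamma$ for some $\gamma>0$ and that $V$ extends to an element of $C([0,T_*];C^1_b)$. Assume also that $X(T_*,\cdot)$ is injective, and that $\partial_t\det\nabla X(T_*,a_*)<0$ at each $a_*\in\overline B$ where $\det\nabla X(T_*,a_*)=0$. Then $T^*>T_*$.

If $a_*\in B$ is such a point and $t-T_*>0$ is small, there is a set of positions of positive measure, each of which is occupied at time $t$ by at least three particles with labels near $a_*$ and distinct velocities.
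\end{corollary}

For small mass it suffices to inspect the free motion $a+tu_0(a)$.

\begin{theorem}\label{thm:small}
Let $\rho_0=\varepsilon\bar\rho$ with $\bar\rho$ fixed.
\begin{enumerate}
\item If the free motion is transversal on $[0,T]$, then $T^*>T$ for all small $\varepsilon$, and $\sup_{t\le T}\|V(t)-u_0\|_{W^{1,\infty}}\to0$ as $\varepsilon\to0$.
\item Assume that the free motion is transversal on every $[0,T]$, and that $u_0$ is injective on $\overline B$ with invertible derivative. Then $T^*=\infty$ for all small $\varepsilon$. For large $t$ we have $\|\varrho(t)\|_{L^\infty}\lesssim\varepsilon t^{-3}$ and $\|E(t)\|_{L^\infty}\lesssim\varepsilon t^{-2}$. Moreover there are $X_\infty$, $V_\infty$ such that, uniformly on $B$,
\begin{equation}\label{scatt}
X(t,a)=tV_\infty(a)-\kappa\ln(t)\,E_\infty(V_\infty(a))+X_\infty(a)+O(t^{-1}\ln t),
\end{equation}
where $E_\infty=K*(V_\infty)_\#\rho_0$.
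\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:examples}
\begin{enumerate}
\item Let $u_0$ be a gradient. Suppose that the least eigenvalue of $\nabla u_0$ attains a negative minimum $-1/T_*$ at a single point $a_*\in B$, and is simple there. This is the usual pancake scenario of \cite{Z,ASZ}. The map $a+T_*u_0$ is the gradient of a strictly convex function, hence injective. By the proof of Corollary \ref{cor:first}, the free motion is transversal up to $T_*$, and so up to some $T>T_*$. Theorem \ref{thm:small}(1) then gives solutions with $\det\nabla X(T,a_*)<0$, with no a priori assumption on the solution.
\item Let $u_0=(u_1(a),u_\perp(a_2,a_3))$, with $\partial_1u_1<0$ and $\nabla u_\perp$ positive definite. If the first two terms in \eqref{deft} are small, then $n_1$ is not small and $a-a'$ is nearly parallel to $e_1$, so the third term is not small. Hence Theorem \ref{thm:small}(2) applies to $u_0$ and to all $C^1$-close fields. Here $\det\nabla u_0<0$, so every particle in $B$ passes through a caustic before it scatters.
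\end{enumerate}
\end{remark}

\subsubsection{Prior work}
For bounded distribution functions, global well-posedness of \eqref{VP} goes back to Pfaffelmoser \cite{Pf} and Lions and Perthame \cite{LP}. The uniqueness criteria of Loeper \cite{Lo} and Miot \cite{Mi} require $\varrho$ to be bounded or nearly so. Modified scattering near vacuum is due to \cite{CK,IPWW}. Among singular measures, the sum of a density and a point charge is treated in \cite{MMP,PWY,KW}.

For cold data, the rigorous results in three dimensions that we know of concern the time during which each stream is a smooth graph over $x$. They include the time analyticity of trajectories \cite{ZF} and the mean field limit \cite{Se}; see \cite{BEH} for superpositions of such streams. In one space dimension the kernel is bounded. There Zheng and Majda \cite{ZM} construct global weak solutions for measure data, and uniqueness can fail \cite{MMZ}.

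Shell crossing has long been studied in plasma physics \cite{Da} and in cosmology \cite{Z,ASZ}. The evolution after it has been described numerically and by formal expansions; see \cite{TC,RFH} and the survey \cite{Ra}. To our knowledge, Theorem \ref{thm:main} is the first existence or uniqueness theorem past shell crossing in more than one dimension without symmetry.

\subsection{The method of layers}
We work with $X$ in a H\"older space, as in the Lagrangian theory of incompressible flow \cite{MB}. Away from caustics the Schauder estimate gives $E\in C^{1,\gamma}$. Near a caustic this is false, and we use three observations.

First, $\tr>0$ allows only one direction to collapse. Slicing the labels across this direction writes the sheet locally as a family of $C^{1,\gamma}$ surfaces, which we call \emph{layers}. These pile up but do not degenerate. By classical potential theory \cite{Gu}, the field of each layer is bounded, and H\"older continuous apart from a jump.

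Second, a particle at label distance $r$ from a layer can cross it only with relative speed comparable to $r$. Integrating in time along trajectories, in the spirit of \cite{Pf}, makes the gradient of the field integrable. The jump contributes a term of size $1/r$. It comes multiplied by a difference between two labels at distance $r$, which is $O(r^\gamma)$, so the sum over layers converges. To get H\"older continuity of this term we need control of the relative speed near the crossing. This comes from the equation itself: particles that are close in space have nearly the same acceleration on average.

Third, the H\"older estimate at scale $d$ loses one factor $\ln(1/d)$, from the dyadic values of $r$ between $d$ and $1$. Since \eqref{Lag} is of second order, a kick at time $s$ affects $X(t)$ with weight $t-s$. With this weight the logarithm can be absorbed by an exponent that decreases in time. This device is familiar from transport by log-Lipschitz fields \cite{BC}.

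\subsection{Further remarks and perspectives}
Theorem \ref{thm:main} is not a global theorem for general cold data. Alternative (2) covers two events that should be expected in a general flow at later times: the collapse of two directions at once, and a tangency between one stream and a caustic of another. In both cases a formal computation suggests that $\nabla V$ diverges logarithmically, so a different class of solutions would be needed. Our criterion also includes the test particles, although $u_0$ may be chosen freely away from the gas. Finally, we do not prove that the solution is the limit of classical solutions as the temperature tends to zero.

\subsection{Organization of the paper}
Section \ref{sec:kin} describes the geometry of transversal motions, and Section \ref{sec:field} estimates the force. Section \ref{sec:nl} proves uniqueness and continuation. The main results are deduced in Section \ref{sec:final}.

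\medskip\noindent\textbf{Notation.} We write $\|\cdot\|_{C^\theta}=\|\cdot\|_{L^\infty}+[\,\cdot\,]_\theta$, so that $\|\cdot\|_{C^{\theta'}}\le3\|\cdot\|_{C^\theta}$ for $\theta'\le\theta$. The matrix $\nabla X$ has entries $\partial X_i/\partial a_j$. We set $m=\|\rho_0\|_{C^2}$, and fix balls $B''\Subset B'\Subset B$ with $\operatorname{supp}\rho_0\subset B''$. The sign $\kappa$ plays no role in the estimates and is omitted there.

\section{Kinematics of transversal motions}\label{sec:kin}

\subsection{Admissible motions}
Let $\tr'$ be defined as in \eqref{deft}, with $a'$ restricted to $B'$.

\begin{definition}
Let $A\ge1$, $\theta_1>0$, and let $\theta:[0,T]\to[\theta_1,1/4]$ be continuous and nonincreasing. A motion is \emph{admissible} if $\nabla X(0)$ is the identity and, for all $t\in[0,T]$,
\[
\|\nabla X(t)\|_{C^{\theta(t)}}+\|V(t)\|_{W^{1,\infty}}\le A,\qquad \tr'(X(t),V(t))\ge1/A .
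\]
\end{definition}

In Sections \ref{sec:kin} and \ref{sec:field}, implicit constants may depend on $A$, $\theta_1$, the three balls, and upper bounds for $T$ and $m$. They do not otherwise depend on $\theta$. Note that $\nabla X$ is $A$-Lipschitz in time.

\begin{lemma}\label{lem:avg}
Let $(X^i,V^i)$ be a family of pairs that depends pointwise continuously on $i$ in a connected set. Assume that $\tr'(X^i,V^i)\ge c$ and $\|\nabla X^i-\nabla X^j\|_{L^\infty}\le c/8$ for all $i,j$. Then every average of the family satisfies $\tr'\ge c/4$. The same holds with any other set in place of $B'$.
\end{lemma}

\begin{proof}
Fix $a,a',n$. Suppose that for the average the first two terms in \eqref{deft} add up to less than $c/4$. For each member they then add up to less than $c/2$, so $|n\cdot(V^i(a)-V^i(a'))|\ge\frac c2|a-a'|$. By connectedness the sign does not depend on $i$, and the bound passes to the average.
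\end{proof}

In particular, if $X$ is admissible and its transversality bound holds for $a'$ in a neighborhood of $\overline{B'}$, then all averages of small translates $X(t,\cdot+w)$ are admissible with constant $4A$.

\subsection{Cells and layers}
Let $X$ be admissible. Choose small constants $\eta\gg h\gg h'$, in this order. Take a smooth partition of unity $\sum_Q\chi_Q=1$ on $[0,T]\times B''$ into $O(1)$ \emph{cells} $Q$ with centers $(t_Q,a_Q)\in[0,T]\times B''$. We require $\chi_Q$ to be supported in $\{|t-t_Q|<h',\ |a-a_Q|<h\}$ and to have derivatives $O(1)$. Put
\[
I_Q=[t_Q-h',t_Q+h']\cap[0,T],\qquad U_Q=\{|a-a_Q|<100A^2h\}.
\]
For small $h$ we have $U_Q\subset B'$, and $|\nabla X-\nabla X(t_Q,a_Q)|\le\eta/2$ on $I_Q\times U_Q$.

Let $s_1\le s_2\le s_3$ be the singular values of $\nabla X(t_Q,a_Q)$. If $s_1\ge\eta$, we call $Q$ \emph{regular}. Then $X(t,\cdot)$ is uniformly bi-Lipschitz on $U_Q$ for $t\in I_Q$. Every cell with $0\in I_Q$ is regular.

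If $s_1<\eta$, we call $Q$ \emph{singular}. In this case $s_2\ge1/(2A)$. Indeed, in \eqref{deft} take $a'=a_Q$, and let $a\to a'$ along the right singular vector of $s_1$. Choose $n$ orthogonal to $V(a)-V(a')$ in the plane of the left singular vectors of $s_1,s_2$. This gives $s_1+s_2\ge1/A$.

In a singular cell we use orthonormal coordinates $a=(b,\sigma)$, centered at $a_Q$, and $x=(x_1,x_\perp)$, in which $\nabla X(t_Q,a_Q)=\operatorname{diag}(s_1,s_2,s_3)$. Thus $|\partial_bX|\le2\eta$ on $I_Q\times U_Q$, and $\sigma\mapsto X_\perp$ expands distances by a factor at least $1/(4A)$. For $|b'|\le h$ and $t\in I_Q$, the \emph{layer} $\sigma\mapsto X(t,b',\sigma)$ is therefore a graph $x_1=\Gamma(t,b',x_\perp)$ over the disc of radius $20Ah$ about $X_\perp(t_Q,a_Q)$. We cut $\Gamma$ off outside the disc of half this radius. This extends it to $\R^2$ with $\|\nabla\Gamma\|_{C^{\theta(t)}}\lesssim1$.

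We call a label $a$ \emph{near} if $|X(t_Q,a)-X(t_Q,a_Q)|\le5Ah$, and \emph{far} if this distance is at least $4Ah$. A near label need not be close to $a_Q$, since it may belong to another stream. During $I_Q$, a far particle stays at distance at least $Ah$ from the particles in the support of $\chi_Q$. Two particles that come within $h/2$ of each other during $I_Q$ are both near or both far.

For a near label $a$ and $|b'|\le h$, define the \emph{partner} $a'=a'(t)=(b',\sigma')\in U_Q$ and the \emph{height} $z=z(t)$ by
\[
X_\perp(t,a')=X_\perp(t,a),\qquad z=X_1(t,a)-X_1(t,a').
\]
Let $N=(1,-\nabla\Gamma)$ be the normal to the layer at $X(t,a')$. It is a smooth function of $\nabla X(t,a')$, and $N^T\partial_\sigma X(t,a')=0$, $1\le|N|\le2$. Differentiating in time gives
\begin{equation}\label{zdot}
\dot\sigma'=(\partial_\sigma X_\perp(a'))^{-1}\big(V_\perp(a)-V_\perp(a')\big),\qquad \dot z=N\cdot\big(V(a)-V(a')\big).
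\end{equation}

\begin{lemma}\label{lem:kin}
Let $a=(b,\sigma)$ be near, let $b'\ne b$, and put $r=|a-a'(t_Q)|$. The following hold on $I_Q$.
\begin{enumerate}
\item $|b-b'|\le r\lesssim1$, $\ |a-a'|\simeq r$, and $|z|+|\dot z|+|\dot a'|\lesssim r$.
\item Either $|z|\gtrsim r$ throughout $I_Q$, or $|\dot z|\gtrsim r$ throughout $I_Q$. Hence $z$ has at most one zero. For $\mu>0$, $0<p<1$ and any interval $J\subset I_Q$,
\begin{equation}\label{sub}
|\{s:|z(s)|\le\mu\}|\lesssim\frac\mu r,\qquad \int_J|z|^{p-1}ds\lesssim_p|J|^pr^{p-1}.
\end{equation}
\item Let $\tilde a$ be near, with $|a-\tilde a|\le d$, partner $\tilde a'$ and height $\tilde z$. Then $|a'-\tilde a'|+|z-\tilde z|\lesssim d$. If $d\le r$ and $z(\tau)=0$, then
\begin{equation}\label{cancel}
|\tilde z(\tau)|\lesssim d\,r^{\theta(\tau)}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $r\lesssim1$ because $|X(t,a)-X(t,a')|\ge|a-a'|-2AT$. By \eqref{zdot}, $|\dot z|+|\dot a'|\le C(A)|a-a'|$. The remaining bounds follow from this and Gronwall's lemma.

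(2) Suppose $|z|\le|a-a'|/(8A)$ at some time. For small $h'$ we then have $|z|\le|a-a'|/(4A)$ throughout $I_Q$. Use \eqref{deft} with $n=N/|N|$. The first term is at most $2\eta$, and $|X(a)-X(a')|=|z|$. Hence $|\dot z|\ge|a-a'|/(2A)$. The first bound in \eqref{sub} holds in both alternatives, and it implies the second.

(3) The first claim holds because the inverse of $\sigma\mapsto X_\perp$ is Lipschitz. Now work at time $\tau$, and put $\vartheta=\theta(\tau)$. Since $X(a)=X(a')$, Taylor's formula gives
\[
\tilde z=N^T\nabla X(a)(\tilde a-a)+O(d^{1+\vartheta})=N^T\nabla X(a')(\tilde a-a)+O(dr^\vartheta).
\]
It remains to show that $|N^T\partial_bX(a')|\lesssim r^\vartheta$, and for this we may assume that $r$ is small. From $X(a)=X(a')$ we get $\nabla X(a')(a-a')=O(r^{1+\vartheta})$. The last two components give $|\sigma-\sigma'|\le|b-b'|+O(r^{1+\vartheta})$, so $|b-b'|\gtrsim r$. Multiplying by $N^T$ gives $|b-b'|\,|N^T\partial_bX(a')|\lesssim r^{1+\vartheta}$.
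\end{proof}

\section{Bounds on the electric field}\label{sec:field}

\subsection{A single stream and a single layer}
In the next two lemmas, $\theta\in[\theta_1,1/4]$ is a number.

\begin{lemma}\label{lem:stream}
Let $Z$ be uniformly bi-Lipschitz on a ball $U$ of radius $O(1)$, with $\|\nabla Z\|_{C^\theta}\lesssim1$. For $g\in C^\theta_c(U)$, the field $F[g]=K*Z_\#g$ satisfies $\|F[g]\|_{C^{1,\theta}(\R^3)}\lesssim\|g\|_{C^\theta}$. Along a family $Z+\lambda Y$ of such maps, $F[g]$ is $C^1$ in $(\lambda,x)$, and
\begin{equation}\label{dlambda}
\partial_\lambda F[g]=-\sum_j\partial_jF[Y_jg].
\end{equation}
\end{lemma}

\begin{proof}
The density of $Z_\#g$ is $(g/|\det\nabla Z|)\circ Z^{-1}$, whose $C^\theta$ norm is $\lesssim\|g\|_{C^\theta}$. The first claim is thus the Schauder estimate for the Newtonian potential \cite[Chapter 4]{GT}. The identity \eqref{dlambda} holds in distributions. Its right side and $\nabla_xF[g]$ are bounded in $C^\theta_x$ and weakly continuous in $\lambda$, hence jointly continuous.
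\end{proof}

\begin{lemma}\label{lem:layer}
Let $\|\nabla\Gamma\|_{C^\theta(\R^2)}\lesssim1$, and let $g$ be supported in a disc of radius $O(1)$, with $\|g\|_{C^\theta}\le1$. Set
\[
F(x)=\int_{\R^2}K(x_1-\Gamma(y),x_\perp-y)\,g(y)\,dy,\qquad z=x_1-\Gamma(x_\perp).
\]
Then for $z\ne0$
\begin{equation}\label{layerbd}
|F|\lesssim1,\qquad |\nabla F|\lesssim|z|^{\theta-1},\qquad |\nabla^2F|\lesssim|z|^{\theta-2}.
\end{equation}
The limits as $z\to0^\pm$ exist uniformly. Their difference is $4\pi g(x_\perp)N/|N|^2$, where $N=(1,-\nabla\Gamma(x_\perp))$.
\end{lemma}

\begin{proof}
Fix $x$. Compare with the tangent plane to the graph at $x_\perp$, charged with the constant density $g(x_\perp)$. The field of this plane is constant on each side, so its derivatives vanish. For $j=0,1,2$, the integrands of the $j$-th derivatives of the two fields differ by
\[
O\big(|y-x_\perp|^\theta(|z|+|y-x_\perp|)^{-2-j}\big).
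\]
For $j=1,2$ the integral of this is $O(|z|^{\theta-j})$. Clearly $|F|\lesssim1$ for $|z|\ge1$. Integrating $\partial_1F$ from there gives the bound on $F$ and the uniform limits. For $j=0$ the difference is integrable on $|y-x_\perp|\le1$, uniformly in $z$. So $F$ has the same jump as the field of a flat disc, which is the stated one.
\end{proof}

In a singular cell, the field generated by a density $g$ supported in $\{|a-a_Q|<h\}$ is $\int F_{b'}[g]\,db'$, where
\[
F_{b'}[g](t,x)=\int K\big(x-X(t,b',\sigma)\big)g(b',\sigma)\,d\sigma .
\]
Changing variables to $y=X_\perp$, we may apply Lemma \ref{lem:layer} with any exponent in $[\theta_1,\theta(t)]$. The jump at $X(t,a')$ is
\begin{equation}\label{jump}
\mathbf j=\frac{4\pi g(a')}{\det\partial_\sigma X_\perp(t,a')}\,\frac N{|N|^2}.
\end{equation}
Off the layer, $F_{b'}[g]$ is continuous in $(t,x)$ and satisfies \eqref{dlambda}. Since the one-sided limits are uniform, it is jointly continuous up to each side of the moving layer.

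\subsection{The force along trajectories}
Let $\N_g$ denote $\N$ with $\rho_0$ replaced by a function $g$ supported in $B''$.

\begin{lemma}\label{lem:force}
Let $X$ be admissible and $\|g\|_{C^1}\le1$.
\begin{enumerate}
\item For every $a$ and $\mu>0$,
\[
\int_0^T\int_{|X(t,a)-X(t,a')|\le\mu}\big|K(X(t,a)-X(t,a'))\,g(a')\big|\,da'dt\lesssim\mu^{1/2}.
\]
Moreover $|\N_g(X)(t,a)|\lesssim1$ for almost every $t$.
\item If $|X(t,a)-X(t,\bar a)|\le\mu\le1/2$ for all $t$ in an interval $J$, then
\[
\int_J|\N_g(X)(t,a)-\N_g(X)(t,\bar a)|\,dt\lesssim\mu\ln(1/\mu).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We argue cell by cell. For regular cells and far labels, the density near the particle is bounded and the field is bounded and Lipschitz, so both claims hold.

Let $a$ be near in a singular cell. In (1), one layer contributes at most $C\ln_+(C\mu/|z|)\lesssim(\mu/|z|)^{1/2}$. By \eqref{sub} the time integral of this is $O(\mu^{1/2}|b-b'|^{-1/2})$, which is integrable in $b'$. We may thus apply Fubini's theorem, and \eqref{layerbd} bounds $\N_g$.

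In (2) we may assume $\mu\le h/2$ and that both labels are near. By \eqref{layerbd}, one layer contributes $O(\mathbf 1_{\{|z|\le C\mu\}}+\mu|z|^{\theta_1-1})$. By \eqref{sub} the time integral is $O(\min(1,\mu/r)+\mu r^{\theta_1-1})$. Now integrate in $b'$, using $r\ge|b-b'|$.
\end{proof}

Part (2) motivates the following property of a motion, for $0<d\le1/2$ and a constant $H$:
\begin{equation}\tag{$\mathrm H_d$}
\mu\ge d,\quad \sup_{t\in J}|X(t,a)-X(t,\bar a)|\le\mu\quad\Longrightarrow\quad \operatorname*{osc}_{t\in J}\big(V(t,a)-V(t,\bar a)\big)\le H\mu\ln(1/d),
\end{equation}
for all labels $a,\bar a$ and all intervals $J$. By Lemma \ref{lem:force}, an admissible solution of \eqref{Lag} satisfies $(\mathrm H_d)$ for every $d$, with $H\lesssim1$. From now on implicit constants may depend on $H$.

\subsection{Dependence on the motion}
For a weight $\phi$ on $[0,T]$, put
\[
\I_\phi(X)(a)=\int_0^T\phi(s)\,\N(X)(s,a)\,ds .
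\]
We call $\phi$ an \emph{$\ell$-weight} if $0\le\phi\le\ell\lesssim1$, $\Lip\phi\le2$ and $\phi(T)=0$. In that case we set
\begin{equation}\label{omega}
\Phi=\sup_s\phi(s)\,d^{\theta(s)},\qquad \omega_\phi(d)=\Phi\ln(1/d)+\ell^{1/2}d^{\theta(T)}.
\end{equation}
The following is the central estimate of the paper.

\begin{proposition}\label{prop:key}
Let $X^\lambda=X^0+\lambda Y$ be admissible for all $\lambda\in[0,1]$, and let
\[
\|Y\|_1=\sup_t\|Y(t)\|_{C^{\theta(t)}},\qquad \|Y\|=\|Y\|_1+\|\partial_tY\|_{L^\infty},\qquad D_\phi=\I_\phi(X^1)-\I_\phi(X^0).
\]
\begin{enumerate}
\item[(a)] Let $J$ be an interval. Suppose that, for all $a$, $\lambda$ and unit vectors $e$, the set
\[
\{e\cdot a':\ a'\in B'',\ X^\lambda(s,a')=X^\lambda(s,a)\text{ for some }s\in J\}
\]
has measure at most $\nu$. (This always holds with $\nu\lesssim1$.) If $|\phi|\le\mathbf 1_J$, then
\[
\|D_\phi\|_{L^\infty}\lesssim m\,(|J|+\nu)^{\theta_1}\|Y\|_1 .
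\]
\item[(b)] Let $\phi$ be an $\ell$-weight. Suppose that $X^0$ and $X^1$ satisfy $(\mathrm H_d)$, and that $\|Y\|\le d^{1-\theta(T)}$. Then
\[
|D_\phi(a)-D_\phi(\tilde a)|\lesssim m\,\|Y\|\,\omega_\phi(d)\qquad\text{whenever }|a-\tilde a|\le d .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
In (a) we may assume, by approximation, that $\phi$ is continuous and $\phi(T)=0$. It suffices to prove the bounds for $\partial_\lambda\I_\phi(X^\lambda)$. Fix $\lambda$, write $X=X^\lambda$, and use the cells of $X$. They remain valid for nearby $\lambda$. We treat one cell, with $g=\chi_Q\rho_0$, and suppress the factor $m$.

\medskip\noindent\emph{Step 1: the derivative.}
Let $F$ be the field of the cell, or of one layer. By \eqref{dlambda}, where $F$ is differentiable the $\lambda$-derivative of $F[g](s,X(s,a))$ is
\[
G(s,a)=\sum_j\Big(Y_j(s,a)\,\partial_jF[g]-\partial_jF[Y_jg]\Big)(s,X(s,a)).
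\]
For a regular cell, Lemma \ref{lem:stream} gives $\|G(s)\|_{C^{\theta(s)}}\lesssim\|Y\|_1$. The same holds on the far labels of a singular cell, where the kernel is smooth. These contributions satisfy (a) and (b).

Now let $a$ be near in a singular cell, and fix a layer $b'\ne b$. By \eqref{layerbd},
\begin{equation}\label{Gbd}
|G(s,a)|\lesssim\|Y\|_1|z|^{p-1},\qquad \theta_1\le p\le\theta(s).
\end{equation}
If $z$ has a zero $\tau\in I_Q$, then $\partial_\lambda\tau=-q/\dot z$, where
\[
q=\partial_\lambda z=N\cdot\big(Y(\tau,a)-Y(\tau,a')\big).
\]
Remove a small interval around $\tau$, differentiate in $\lambda$, and shrink the interval, using \eqref{Gbd} and \eqref{sub}. This gives
\begin{equation}\label{formula}
\partial_\lambda\int\phi\,F_{b'}[g](s,X(s,a))\,ds=\int\phi\,G\,ds+\phi(\tau)\,\J,\qquad \J=\frac{\mathbf j\,q}{|\dot z|}\bigg|_{s=\tau},
\end{equation}
with $\mathbf j$ as in \eqref{jump}. The last term is absent if there is no zero. No other boundary terms arise, because $\phi\chi_Q$ vanishes at both ends of $I_Q$; recall that $0\notin I_Q$. By Lemma \ref{lem:kin},
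\begin{equation}\label{Jbd}
|q|\lesssim\|Y\|_1r^p,\qquad |\J|\lesssim\|Y\|_1r^{p-1},\qquad \theta_1\le p\le\theta(\tau).
\end{equation}
Thus \eqref{formula} is $O(\|Y\|_1|b-b'|^{\theta_1-1})$, and it may be integrated in $b'$.

\medskip\noindent\emph{Step 2: proof of (a).}
By \eqref{sub} and \eqref{Gbd}, the first term in \eqref{formula} contributes $O(|J|^{\theta_1}\|Y\|_1)$. The second term is nonzero only for $b'$ in a set of measure at most $\nu$. By \eqref{Jbd} it contributes $O(\nu^{\theta_1}\|Y\|_1)$.

\medskip\noindent\emph{Step 3: the first term of \eqref{formula} in (b).}
By (a) we may assume that $d$ is small, and then that $a$ and $\tilde a$ are both near. We suppress the factor $\|Y\|$ and mark the quantities attached to $\tilde a$ by a tilde. Let $C_0$ be a large constant.

First take the layers with $r\le C_0d$. Here $|z|\lesssim d$. By \eqref{sub}, \eqref{Gbd} and \eqref{Jbd}, both terms of \eqref{formula} are $O(\Phi d^{-\theta_1}|b-b'|^{\theta_1-1})$. The same holds for $\tilde a$. Since $|b-b'|\lesssim d$, these layers contribute $O(\Phi)$.

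From now on let $r\ge C_0d$, so that $\tilde r\simeq r$. For a large constant $C$, \eqref{layerbd} gives
\[
|G(s,a)-G(s,\tilde a)|\lesssim
\begin{cases}
d^{\theta(s)}|z|^{\theta_1-1}+d\,|z|^{\theta(s)-2},&|z|\ge Cd,\\
|z|^{\theta(s)-1}+|\tilde z|^{\theta(s)-1},&|z|\le Cd .
\end{cases}
\]
In the second case also $|\tilde z|\lesssim d$. After multiplication by $\phi(s)$, the two lines are bounded by constant multiples of
\[
\Phi|z|^{\theta_1-1}+\frac\Phi d\Big(\frac{|z|}d\Big)^{-7/4}\qquad\text{and}\qquad
\frac\Phi d\Big(\frac{|z|}d\Big)^{\theta_1-1}+\frac\Phi d\Big(\frac{|\tilde z|}d\Big)^{\theta_1-1}
\]
respectively. By \eqref{sub}, the time integral is $O(\Phi r^{\theta_1-1}+\Phi/r)$. Since $r\ge\max(d,|b-b'|)$, the integral in $b'$ is $O(\Phi\ln(1/d))$.

\medskip\noindent\emph{Step 4: the jump term in (b).}
Still let $r\ge C_0d$. By symmetry we may assume that $z(\tau)=0$ for some $\tau\in I_Q$. Put $\vartheta=\theta(\tau)$ and $\Delta=dr^{\vartheta-1}$, so that
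\begin{equation}\label{Delta}
\Delta\le d^\vartheta,\qquad r\Delta\lesssim d .
\end{equation}
By \eqref{cancel}, $|\tilde z(\tau)|\lesssim r\Delta\lesssim d$. For large $C_0$, Lemma \ref{lem:kin}(2) then gives $|\dot{\tilde z}|\gtrsim r$ on $I_Q$. So either $\tilde z$ has a zero $\tilde\tau$ with $|\tilde\tau-\tau|\lesssim\Delta$, or $\tau$ is within $O(\Delta)$ of an end of $I_Q$, where $\phi\chi_Q$ vanishes.

In the second case we must bound $\phi(\tau)\J$. In the first case we write
\[
\phi(\tau)\J-\phi(\tilde\tau)\tilde\J=\phi(\tau)(\J-\tilde\J)+(\phi(\tau)-\phi(\tilde\tau))\tilde\J .
\]
Let $\theta=\theta(T)$. By \eqref{Jbd}, the term of the second case and the last term above are both bounded by a multiple of
\[
\min(\Delta,\ell)\,r^{\theta-1}\lesssim\ell^{1/2}(dr^{\theta-1})^{1/2}r^{\theta-1}\le\ell^{1/2}d^{\theta}r^{\theta/2-1}.
\]
This contributes $O(\ell^{1/2}d^{\theta(T)})$ after integration in $b'$.

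It remains to bound $\J-\tilde\J$. Let $a'=a'(\tau)$ and $\tilde a'=\tilde a'(\tilde\tau)$. By Lemma \ref{lem:kin} and \eqref{Delta}, $|a'-\tilde a'|\lesssim d$. The functions $\nabla X$, $Y$ and $g$ are Lipschitz in time, and $C^\vartheta$ in $a$ at time $\tau$. Hence
\begin{equation}\label{diffs}
|N-\tilde N|+|\mathbf j-\tilde{\mathbf j}|+|q-\tilde q|\lesssim d^\vartheta+\Delta\lesssim d^\vartheta .
\end{equation}
Between the times $\tau$ and $\tilde\tau$, the particles $a$ and $a'$ of the motion $X^\lambda$ stay within distance $Cr\Delta\lesssim d$ of each other. The assumption $\|Y\|\le d^{1-\theta}$ gives
\[
|Y(s,a)-Y(s,a')|\lesssim d\,(r/d)^{\theta}\le d^{3/4}r^{1/4}.
\]
So in both motions $X^0$ and $X^1$ these particles stay within $Cd^{3/4}r^{1/4}$. By $(\mathrm H_d)$, the relative velocity $V^\lambda(a)-V^\lambda(a')$ changes by $O(d^{3/4}r^{1/4}\ln(1/d))$ between $\tau$ and $\tilde\tau$. Replacing $a,a'$ by $\tilde a,\tilde a'$ changes it by $O(d)$. Together with \eqref{zdot} and \eqref{diffs}, this gives
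\[
|\dot z(\tau)-\dot{\tilde z}(\tilde\tau)|\lesssim rd^\vartheta+r\,(d/r)^{3/4}\ln(1/d).
\]
Since $|q|\lesssim r^\vartheta$ and $\vartheta\le1/4$, we obtain
\[
\phi(\tau)|\J-\tilde\J|\lesssim\frac{\phi(\tau)}r\Big(d^\vartheta+r^\vartheta\Big(\frac dr\Big)^{3/4}\ln\frac1d\Big)\le\frac\Phi r\Big(1+\Big(\frac dr\Big)^{1/2}\ln\frac1d\Big).
\]
The integral of this in $b'$ is $O(\Phi\ln(1/d))$, which completes the proof.
\end{proof}

Applied to translations of the label, the proposition gives a priori bounds.

\begin{corollary}\label{cor:apriori}
Let $X$ be admissible, with its transversality bound valid for $a'$ in a neighborhood of $\overline{B'}$.
\begin{enumerate}
\item[(a)] Let $|\phi|\le\mathbf 1_J$ with $|J|\le\ell$, and let $s_0\in J$. Suppose that for every $x$, the projection of $\{a'\in B'':|X(s_0,a')-x|\le5A\ell\}$ on any line has measure at most $\nu$. Then $\Lip\I_\phi(X)\lesssim m(\ell+\nu)^{\theta_1}$.
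\item[(b)] Let $\phi$ be an $\ell$-weight, and let $X$ satisfy $(\mathrm H_d)$. Then $|\nabla\I_\phi(X)(a)-\nabla\I_\phi(X)(\tilde a)|\lesssim m\,\omega_\phi(d)$ at all points of differentiability with $|a-\tilde a|\le d$.
\end{enumerate}
\end{corollary}

\begin{proof}
For small $w\in\R^3$, put $X^w=X(t,\cdot+w)$ and $g=\rho_0(\cdot+w)-\rho_0$. A change of variables gives
\[
\I_\phi(X)(\cdot+w)-\I_\phi(X)=\big(\I_\phi(X^w)-\I_\phi(X)\big)+\int\phi\,\N_g(X^w)\,ds .
\]
By Lemma \ref{lem:avg}, the segment from $X$ to $X^w$ is admissible, and $\|X^w-X\|\lesssim|w|$. So Proposition \ref{prop:key} applies to the first term once $|w|$ is small in terms of $\ell$ and $d$. In the second term, $\|g\|_{C^1}\lesssim m|w|$. By Lemma \ref{lem:force} this term is $O(m\ell|w|)$ in case (a). In case (b) its increments are $O(m\ell|w|\,d\ln(1/d))$. Divide by $|w|$ and let $w\to0$.
\end{proof}

\section{Nonlinear analysis: bootstrap propagation}\label{sec:nl}

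Given $t_1\ge0$, $\ell>0$ and $0<\theta_0\le1/4$, we use the exponent
\begin{equation}\label{theta}
\theta(s)=\theta_0-\frac{\theta_0}{4\ell}(s-t_1+\ell)_+,\qquad 0\le s\le t_1+\ell,
\end{equation}
and $\theta_1=\theta_0/2$. For $t\le t_1+\ell$ we split $(t-s)_+=\phi_1(s)+\phi_2(s)$, where
\[
\phi_2(s)=\min\big\{(t-s)_+,\ (s-t_1+\ell)_+\big\}.
\]
Then $\phi_1$ vanishes for $s\ge t_1$, and $\phi_2$ is an $\ell$-weight on $[0,t]$. On the support of $\phi_2$ we have $\theta(s)=\theta(t)+\theta_0(t-s)/(4\ell)$. Since $\sup_{u\ge0}ud^{cu}\le1/(c\ln(1/d))$, the logarithm in \eqref{omega} is absorbed:
\begin{equation}\label{absorb}
\omega_{\phi_2}(d)\lesssim\ell^{1/2}d^{\theta(t)}\qquad\text{on }[0,t].
\end{equation}

\subsection{Uniqueness}

\begin{proposition}\label{prop:uniq}
Two transversal solutions on $[0,T]$ coincide.
\end{proposition}

\begin{proof}
Suppose that $X^0=X^1$ on $[0,t_1]$, where $0\le t_1<T$. It suffices to show that they agree on $[0,t_1+\ell]$ for some $\ell>0$. Let $\theta_0\le1/4$ be a H\"older exponent for both, and put $Y=X^1-X^0$.

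For $t_1\le t\le t_1+\ell$, the pairs $(X^i(s),V^i(s))$ with $i\in\{0,1\}$ and $s\in[t_1,t]$ form a connected family. By Lemma \ref{lem:avg}, the segment $X^0+\lambda Y$ is admissible on $[0,t_1+\ell]$ for small $\ell$, with constants independent of $\ell$. We use the exponent \eqref{theta} and take all norms on this interval.

Proposition \ref{prop:key}(a) gives $\|\partial_tY\|_{L^\infty}\lesssim\|Y\|_1$. Hence $\|Y\|\lesssim\|Y\|_1$ and $\|Y\|_{L^\infty}\lesssim\ell\|Y\|_1$. Since $Y$ vanishes before $t_1$, we have $Y(t)=D_{\phi_2}$.

Let $d=|a-\tilde a|\le1/2$. If $\|Y\|\le d^{1-\theta(t)}$, then Proposition \ref{prop:key}(b) and \eqref{absorb} give
\[
|Y(t,a)-Y(t,\tilde a)|\lesssim\ell^{1/2}\|Y\|\,d^{\theta(t)}.
\]
If $\|Y\|>d^{1-\theta(t)}$, the same bound follows from $\|\nabla Y(t)\|_{L^\infty}\lesssim\ell$. Thus $\|Y\|_1\lesssim\ell^{1/2}\|Y\|_1$, and $Y=0$ for small $\ell$.
\end{proof}

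\subsection{Existence and continuation}

\begin{proposition}\label{prop:exist}
Let $X$ be a transversal solution on $[0,t_1]$, where $t_1\ge0$, and let $\delta>0$. In each of the following cases, $X$ extends to a transversal solution on $[0,t_1+\ell]$ such that $\|V(t)-V(t_1)\|_{W^{1,\infty}}\le\delta$ for $t\ge t_1$.
\begin{enumerate}
\item Every level set of $X(t_1,\cdot)$ in $\overline B$ has one dimensional Hausdorff measure zero, and $\ell$ is small enough.
\item We have $t_1=0$, the free motion is transversal on $[0,\ell]$, and $m$ is small enough. In this case $\|\nabla X(t)\|_{C^{1/16}}$ is bounded independently of $m$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\gamma\le1/4$ and $A_0$ such that $\|\nabla X\|_{C^\gamma}+\|V\|_{W^{1,\infty}}\le A_0$, $\|u_0\|_{C^{1,\gamma}}\le A_0$ and $\tr\ge1/A_0$ on $[0,t_1]$. In case (2), take $\gamma=1/4$ and require the same of the free motion on $[0,\ell]$. Let $\theta$ be given by \eqref{theta} with $\theta_0=\gamma/2$. We may assume that $\delta$ is small in terms of $A_0$, and in case (2) also in terms of $\ell$.

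\medskip\noindent\emph{Step 1: approximations.}
Let $S_\beta$ be convolution in $a$ with a smooth even probability density supported in $|a|\le\beta$. Define $\hat X$ and $X^\beta=S_\beta\hat X$ by
\begin{equation}\label{scheme}
\hat X=X\ \text{ on }[0,t_1],\qquad \partial_t^2\hat X(t)=\N(X^\beta)(t-\beta^2)\ \text{ for }t>t_1.
\end{equation}
Here $\hat X$ is $C^1$ in time, and $\N=0$ at negative times. Because of the delay, \eqref{scheme} is solved explicitly in steps of length $\beta^2$, as long as $X^\beta$ is admissible. We show by induction on these steps that, for small $\beta$ and $t_1\le t\le t_1+\ell$,
\begin{equation}\label{boot}
\|\partial_t\hat X(t)-V(t_1)\|_{W^{1,\infty}}\le\delta,\qquad [\nabla X^\beta(t)]_{\theta(t)}\le A_1 .
\end{equation}
The constant $A_1$ is chosen in Step 3. Assume that \eqref{boot} holds up to time $t'=t-\beta^2$.

By Lemma \ref{lem:avg}, $X^\beta=S_\beta X$ has transversality constant at least $1/(4A_0)$ on $[0,t_1]$, for $a'$ at distance more than $\beta$ from $\partial B$. The same holds for the mollified free motion in case (2). The first bound in \eqref{boot} preserves half of this constant up to time $t'$, provided $\ell$ is small in case (1). So $X^\beta$ satisfies the hypotheses of Corollary \ref{cor:apriori} on $[0,t']$, with a constant $A=A(A_0,A_1)$.

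Moreover, $X^\beta$ satisfies $(\mathrm H_d)$ for all $d\ge\beta$. Indeed, $\partial_tV^\beta$ is an average of translates of $\N(X)$ before $t_1$, and of delayed translates of $\N(X^\beta)$ afterwards. Translating, delaying and replacing $X^\beta$ by $X$ all change the distance between two particles by $O(\beta)$. So Lemma \ref{lem:force} applies. On $[0,t_1]$ the constant $H$ does not depend on $A_1$.

\medskip\noindent\emph{Step 2: the Lipschitz bound.}
We have $\partial_t\hat X(t)-V(t_1)=\I_{\mathbf 1_J}(X^\beta)$ with $J=[t_1-\beta^2,t']\cap[0,\infty)$. Lemma \ref{lem:force} and Corollary \ref{cor:apriori}(a) give
\begin{equation}\label{lipclose}
\|\partial_t\hat X(t)-V(t_1)\|_{W^{1,\infty}}\le C(A)\,m\,\big(\ell+\nu(C(A)\ell)\big)^{\theta_1}.
\end{equation}
Here $\nu(\mu)$ is the supremum, over points $x$ and lines, of the measure of the projection of $\{a'\in\overline B:|X(t_1,a')-x|\le\mu\}$.

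In case (1), $\nu(\mu)\to0$ as $\mu\to0$. To see this, take $\mu_k\to0$ and points $x_k$, which we may assume converge to some $x$. The level set of $x$ is compact and null, so it is covered by finitely many open balls whose diameters have an arbitrarily small sum. These balls contain the sets corresponding to $(x_k,\mu_k)$ for large $k$.

\medskip\noindent\emph{Step 3: the H\"older bound.}
Split $(t'-s)_+=\phi_1+\phi_2$ as above. By \eqref{scheme},
\[
\hat X(t)=a+tu_0+\I_{\phi_1}(X^\beta)+\I_{\phi_2}(X^\beta)+\mathcal R(t),
\]
where $\mathcal R$ is affine in $t$. Its coefficients are time integrals of $\N(X)-\N(S_\beta X)$ over $[0,t_1]$, up to errors $O(\beta^2)$ caused by the delay.

Since the mollifier is even, $\|S_\beta X-X\|_{C^{\gamma/4}}\lesssim\beta^{1+3\gamma/4}$. Proposition \ref{prop:key}(a), with the constant exponent $\gamma/4$, gives $\|\mathcal R\|_{L^\infty}\lesssim\beta^{1+3\gamma/4}$. Therefore $\|S_\beta\mathcal R\|_{C^{1,\theta_0}}\lesssim\beta^{\gamma/4}$.

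Let $\beta\le d\le1/2$. Apply Corollary \ref{cor:apriori}(b) to $\phi_1$ on $[0,t_1]$, with the constant exponent $\gamma$. The increments of $\nabla\I_{\phi_1}$ at distance $d$ are then at most $C_0d^\gamma\ln(1/d)\le C_0'd^{\theta_0}$. These constants depend neither on $A_1$ nor, in case (1), on $\ell\le1$. By Corollary \ref{cor:apriori}(b) and \eqref{absorb}, the increments of $\nabla\I_{\phi_2}$ are at most $C(A)m\ell^{1/2}d^{\theta(t)}$.

After $S_\beta$ is applied, these bounds extend to $d\le\beta$, because $|\nabla S_\beta f|$ is at most $C\beta^{-1}$ times the oscillation of $f$ at scale $\beta$. For $d\ge1/2$ we use the bound on $\|\nabla X^\beta\|_{L^\infty}$. Altogether,
\begin{equation}\label{holclose}
[\nabla X^\beta(t)]_{\theta(t)}\le C_1+C(A)\,m\,\ell^{1/2}+O(\beta^{\gamma/4}),
\end{equation}
with $C_1$ independent of $A_1$. Set $A_1=C_1+1$. Then take $\ell$ small in case (1), or $m$ small in case (2), and finally $\beta$ small. The bounds \eqref{lipclose} and \eqref{holclose} give \eqref{boot} at time $t$.

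\medskip\noindent\emph{Step 4: the limit.}
The functions $X^\beta$ and $V^\beta$ are uniformly Lipschitz in $(t,a)$. Along a subsequence they converge locally uniformly to a motion that extends $X$. It satisfies \eqref{boot}, so it is transversal. By Lemma \ref{lem:force}(1), the singular part of the kernel is uniformly integrable. Hence $\int_{t_1}^t\N(X^\beta)(s-\beta^2,a)\,ds$ converges to the corresponding integral for the limit, for every $a$. So the limit solves \eqref{Lag}.
\end{proof}

\section{Main theorems and asymptotic behavior}\label{sec:final}

\subsection{Proof of Theorem \ref{thm:main}}
At $t=0$ the map $X$ is the identity. So Proposition \ref{prop:exist}(1) gives a transversal solution on some interval $[0,\ell]$. Let $T^*$ be the supremum of the times up to which a transversal solution exists. By Proposition \ref{prop:uniq} these solutions define one map $X$ on $[0,T^*)$.

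Suppose that $T^*<\infty$ and that neither (1) nor (2) occurs. By Lemma \ref{lem:force}, $\partial_tV$ is bounded. Thus $(X,V)$ extends to $T^*$ and is a transversal solution on $[0,T^*]$. If (3) fails as well, Proposition \ref{prop:exist}(1) extends it beyond $T^*$, which is a contradiction. Finally, a transversal solution on $[0,T^*]$ can exist only if (3) holds. In that case we include the endpoint in the domain of $X$, and every transversal solution is again a restriction of $X$. \qed

\subsection{Proof of Corollary \ref{cor:first}}
We first show that $X$ is transversal on $[0,T_*]$. If not, the expression in \eqref{deft} tends to zero along a sequence $(t_k,a_k,a_k',n_k)$. Since $X-a$ is bounded, the labels $a_k$ are bounded. Each $X(t,\cdot)$ with $t\le T_*$ is injective, so $a_k-a_k'\to0$. In the limit we find a point $(t,a_*)$ and unit vectors $n,e$ with
\[
n^T\nabla X=0,\qquad \nabla X\,e=0,\qquad n^T\nabla V\,e=0 .
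\]
Then $t=T_*$, and the adjugate of $\nabla X$ is a multiple of $en^T$. It follows that $\partial_t\det\nabla X=0$, contrary to the assumption. Proposition \ref{prop:exist}(1) now gives $T^*>T_*$.

The constant $\delta$ in that proposition is arbitrary. By uniqueness, $\Lip(V(t)-V(T_*))\to0$ as $t\downarrow T_*$. Therefore
\[
\nabla X(t,a_*)=\nabla X(T_*,a_*)+(t-T_*)\big(\nabla V(T_*,a_*)+o(1)\big),
\]
and $\det\nabla X(t,a_*)<0$ for small $t-T_*>0$. The map $X(t,\cdot)$ is proper and has degree one. By Sard's theorem, almost every point near $X(t,a_*)$ has at least three preimages. These lie close to $a_*$, because $X(T_*,\cdot)$ is injective. Their velocities are distinct, by \eqref{deft} with $n$ orthogonal to the range of $\nabla X(T_*,a_*)$. \qed

\subsection{Proof of Theorem \ref{thm:small}}
Part (1) is Proposition \ref{prop:exist}(2), applied on a slightly longer interval. This is possible because the transversality constant of the free motion is continuous in time.

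For part (2), let $\gamma=1/16$. Choose $\delta>0$ such that all maps $Z$ with $\Lip_B(Z-u_0)\le\delta$ are uniformly bi-Lipschitz on $B$. For such maps with $\|\nabla Z\|_{C^\gamma(B)}\lesssim1$, Lemma \ref{lem:stream} gives
\begin{equation}\label{regular}
\|\N(Z)\|_{C^{1,\gamma}(B)}\lesssim\varepsilon,\qquad \|\N(Z)-\N(Z')\|_{C^\gamma(B)}\lesssim\varepsilon\|Z-Z'\|_{C^\gamma(B)}.
\end{equation}

Let $T_1=4/\delta$ and $T_2=T_1+1$. For small $\varepsilon$, Proposition \ref{prop:exist}(2) gives a solution on $[0,T_2]$ with $\Lip(V-u_0)\le\delta/4$. On $[T_1,T_2]$ we then have $\Lip(X/t-u_0)\le\delta/2$. By Lemma \ref{lem:stream}, $\partial_t^2X$ is bounded in $C^{1,\gamma}(\R^3)$ on this interval. From
\[
V(T_2)=X(T_2)-X(T_1)+\int_{T_1}^{T_2}(s-T_1)\,\partial_s^2X\,ds
\]
we get $\|\nabla V(T_2)\|_{C^\gamma}\lesssim1$.

Put $\bar X(t)=X(T_2)+(t-T_2)V(T_2)$ for $t\ge T_2$. Then $\bar X/t$ is a convex combination of $X(T_2)/T_2$ and $V(T_2)$, so $\Lip(\bar X/t-u_0)\le\delta/2$. By homogeneity, $\N(X)=t^{-2}\N(X/t)$. For labels in $B$, we must therefore solve
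\[
W(t)=\int_{T_2}^t\frac{t-s}{s^2}\,\N\Big(\frac{\bar X(s)+W(s)}s\Big)\,ds,\qquad X=\bar X+W .
\]
The continuous $W$ with $\|W(t)\|_{C^{1,\gamma}(B)}\le\delta t/2$ form a complete space for the distance $\sup_tt^{-1}\|W-W'\|_{C^\gamma(B)}$. By \eqref{regular}, for small $\varepsilon$ the right side maps this space to itself and is a contraction. The resulting field $E(t)$ lies in $C^{1,\gamma}(\R^3)$, and we solve the ordinary differential equation for the remaining labels in this field. Since $\nabla X$ is invertible on $\overline B$ for $t\ge T_2$, we obtain a transversal solution on every bounded interval. Thus $T^*=\infty$. Lemma \ref{lem:stream} and its proof, applied to $X/t$, give the decay of $\varrho$ and $E$.

By \eqref{regular}, $V(t)=V_\infty+O(t^{-1})$ in $C^{1,\gamma}(B)$ for some $V_\infty$. Hence $X/t=V_\infty+O(t^{-1}\ln t)$ in the same space. The second bound in \eqref{regular} then gives
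\[
\partial_t^2X=t^{-2}\N(V_\infty)+O(t^{-3}\ln t),\qquad \N(V_\infty)=\kappa E_\infty\circ V_\infty .
\]
Integrating twice yields \eqref{scatt}. \qed

\end{document}
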